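\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ov}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}
\title[The mean eigenvector overlap]{The mean eigenvector overlap of three families of non-normal random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the diagonal eigenvector overlaps, or squared eigenvalue condition numbers, of large random matrices. A formula of Janik, N\"orenberg, Nowak, Papp, and Zahed predicts their mean density from the regularized log potential of the limiting operator. We prove this formula for three families of models.

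For matrices with i.i.d.\ complex entries having a bounded density, we obtain the Chalker--Mehlig law $(1-|z|^2)/\pi$, with no moment assumption beyond the second. For unitarily isotropic matrices, we find an exact identity valid for every $N$, which gives the formula predicted by Belinschi, Nowak, Speicher, and Tarnowski. For Brownian motions in $GL(N;\C)$, the density in logarithmic coordinates is a parabola along each spiral crossing the spectrum.

The proofs adapt the method of Hall and Ho, in which the covariance of the model is varied and the log potential obeys a Hamilton--Jacobi equation. For finite $N$, the overlap is one of the terms of that equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Eigenvector overlaps and their large-$N$ limits}

A Hermitian or unitary random matrix has orthogonal eigenvectors, and its eigenvalues are stable under perturbation. Both properties fail for the Ginibre ensemble, and one quantity measures both failures. Suppose an $N\times N$ matrix $X$ has simple eigenvalues $\lambda_1,\ldots,\lambda_N$, with spectral projections $\Pi_1,\ldots,\Pi_N$. The \textbf{overlap} of $\lambda_j$ is
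\begin{equation}\label{Odef}
O_j=\Tr(\Pi_j^*\Pi_j)=\sum_{p,q}\left|\frac{\partial\lambda_j}{\partial X_{pq}}\right|^2 .
\end{equation}
It is the product of the squared norms of the biorthogonally normalized left and right eigenvectors. We record the eigenvalues and overlaps in the measures
\[
\mu_X=\frac1N\sum_j\delta_{\lambda_j},\qquad \Ov_X=\frac1{N^2}\sum_jO_j\,\delta_{\lambda_j}.
\]

Chalker and Mehlig \cite{CM} found that, for the complex Ginibre ensemble, $\E\Ov_X$ approaches the density $(1-|z|^2)/\pi$ on the unit disk. Rigorous treatments were given in \cite{WS,BD,Fyo}, and the last two papers also determine the limiting law of $O_j/N$. Other exactly solvable cases include the spherical and truncated unitary ensembles \cite{Dub} and finite-rank deformations of the Ginibre ensemble \cite{Zha}.

For matrices with non-Gaussian i.i.d.\ entries, Cipolloni, Erd\H{o}s, Henheik, and Schr\"oder \cite{CEHS} proved that bulk overlaps are at least $N^{1-o(1)}$. Erd\H{o}s and Ji \cite{EJ} bounded their mean by $N^{1+o(1)}$ when the entries have a bounded density. Osman \cite{Osm} then proved that the limiting law of $O_j/N$ is universal. Convergence in law does not give convergence of the mean, since $O_j$ blows up when two eigenvalues collide. Indeed, the mean is infinite for the real eigenvalues of a real Ginibre matrix \cite{Fyo}.

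A second natural class consists of the isotropic matrices, whose law is invariant under multiplication by unitary matrices. Their eigenvalues are described by the single ring theorem \cite{GKZ,RV1,HZ}. Belinschi, Nowak, Speicher, and Tarnowski \cite{BNST} predicted that their mean overlap has the limiting density
\begin{equation}\label{BNSTformula}
\frac{F(|z|)\,(1-F(|z|))}{\pi|z|^2},
\end{equation}
where $F(r)$ is the limiting fraction of eigenvalues of modulus at most $r$. To our knowledge, this prediction has been proved only for solvable ensembles, and the Chalker--Mehlig mean has not been established for general i.i.d.\ entries.

\subsection{Overlaps and the regularized log potential}

These predictions are instances of one formula. For an element $x$ of a tracial von Neumann algebra, put
\[
S(z,\varepsilon)=\tr\left[\log\left((x-z)^*(x-z)+\varepsilon^2\right)\right],\qquad S_0(z)=\lim_{\varepsilon\to0^+}S(z,\varepsilon).
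\]
The Brown measure of $x$ is $\Delta S_0/(4\pi)$. If $x$ is the large-$N$ limit of $X^N$, the formula of Janik, N\"orenberg, Nowak, Papp, and Zahed \cite{JNNPZ} says that $\E\Ov_{X^N}$ should have the limiting density
\begin{equation}\label{overlapFormula}
\Omega(z)=\frac1{4\pi}\left(\lim_{\varepsilon\to0^+}\frac{\partial S}{\partial\varepsilon}(z,\varepsilon)\right)^2 .
\end{equation}
We call this the \textbf{overlap formula}. The expression (\ref{BNSTformula}) was obtained in \cite{BNST} by evaluating (\ref{overlapFormula}) for an $R$-diagonal element.

To see where the difficulty lies, take $x$ to be a fixed matrix $X$. Near $\lambda_j$, the least singular value of $X-z$ is about $|z-\lambda_j|/\sqrt{O_j}$, so $(\partial S/\partial\varepsilon)^2/(4\pi)$ tends to the measure $\Ov_X$ as $\varepsilon\to0$. The overlap formula therefore asserts that the limits $\varepsilon\to0$ and $N\to\infty$ can be exchanged, for a quantity that is carried entirely by the least singular value.

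In this paper, we prove the overlap formula for matrices with independent entries, for isotropic matrices, and for Brownian motions in $GL(N;\C)$. Precise statements are in Section \ref{main.sec}. All our results concern means, and all concern complex matrices. We do not prove the formula for an arbitrary convergent sequence of models; sums of the form $A+UBU^*$, for example, are not covered.

\subsection{The method of proof}

Hall and Ho \cite{HH}, building on Driver, Hall, and Kemp \cite{DHKBrown}, study multiplicative Brownian motions with a variance parameter $s$ and a covariance parameter $\tau$. Running such a motion for time $r$ changes $S$ according to a Hamilton--Jacobi equation \cite[Theorem 4.4]{HH}, which at $\varepsilon=0$ formally reads
\begin{equation}\label{introPDE}
\frac{\partial S}{\partial r}=\re\left[(s-\tau)\left(z^2\Big(\frac{\partial S}{\partial z}\Big)^2-z\frac{\partial S}{\partial z}\right)\right]+\frac s4|z|^2\Big(\frac{\partial S}{\partial\varepsilon}\Big)^2 .
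\end{equation}
Their key idea is to choose the direction in which the model is deformed so that the equation simplifies. Changing $\tau$ with $s$ fixed removes the last term, and the Brown measure is then transported along characteristic curves.

We use the same freedom to isolate the last term. For finite $N$ there is an exact version of (\ref{introPDE}), in which that term is the overlap and the other terms involve only eigenvalues. It then suffices to control the left-hand side, and we do this in three ways.
\begin{itemize}
\item For an isotropic matrix, we deform in the direction $\tau=0$. The law does not change, so the left-hand side is zero.
\item For a model with Gaussian or Brownian noise, we deform in the direction $\tau=s$. The mean log potential is convex in the logarithm of the variance, so its derivative converges when it does.
\item For non-Gaussian entries, a local limit theorem applied to one row shows that the additive form of the equation still holds asymptotically.
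\end{itemize}

Several ingredients come from earlier work. The relevance of Hamilton--Jacobi equations to overlaps was recognized, non-rigorously, in \cite{BGNTW,GNT}. That overlaps are the quadratic variations of diffusing eigenvalues is due to \cite{BD,GW}. Conditioning on all rows but one is a standard device \cite{SST,EJ}, and in the Gaussian case the bound in Point 1 of Theorem \ref{iid.thm} is from \cite{BKMS}. The passage from subharmonicity to convexity in a deformation parameter is also used in \cite{CKMYZ}, to prove convergence of eigenvalues.

\subsection{Table of notation}
\[
\begin{array}{cl}
\Tr,\ \tr & \text{trace and normalized trace}\\
\mu_X,\ \Ov_X & \text{eigenvalue measure and overlap measure of }X\\
\Omega^N & \text{density of }\E\Ov_{X^N}\\
S,\ S_0 & \text{regularized log potential and its limit at }\varepsilon=0\\
\eta_t(z) & \text{maximizer in (\ref{HopfLax}), with }\eta=\eta_1\\
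\rho_n & \text{density of }\sum_q n(q)\xi_q\\
\vartheta & \text{the operator }z\,\partial/\partial z\\
v,\ \delta & \text{real coordinates defined by }z=e^{v\tau}e^{i\delta}
\end{array}
\]

\section{Set-up and statement of results}

\subsection{The random matrix models}

Our first model is $X^N=A^N+Z^N$, where $N\geq2$, the matrix $A^N$ is deterministic, and $Z^N=N^{-1/2}(\xi_{pq})$. The $\xi_{pq}$ are independent copies of a variable $\xi$ that has a bounded density $\rho$ on $\C$ and satisfies
\begin{equation}\label{entries}
\E\xi=\E\xi^2=0,\qquad\E|\xi|^2=1 .
\end{equation}
When we say that $A^N$ \textbf{converges} to $a$, we mean that it is uniformly bounded in norm and converges to $a$ in $*$-distribution.

Let $\mathsf c$ be a circular element of variance one, freely independent of $a$. Zhong \cite[Section 3]{Zho} shows that the potential of $a+\sqrt t\,\mathsf c$ satisfies
\begin{equation}\label{HopfLax}
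S_0(z)=u(t,z):=\max_{\eta\geq0}\left\{\tr\log\left(|a-z|^2+\eta^2\right)-\frac{\eta^2}t\right\},
\qquad
\lim_{\varepsilon\to0^+}\frac{\partial S}{\partial\varepsilon}=\frac{2\eta_t(z)}t,
\end{equation}
where $\eta_t(z)$ is the maximizer. We write $\eta=\eta_1$. The overlap formula thus predicts the density $\eta^2/\pi$. The set where $\eta>0$ is the open set where $\tr|a-z|^{-2}>1$. If $a=0$, then $\eta(z)^2=(1-|z|^2)_+$.

Second, we call a random matrix $X$ \textbf{isotropic} if it is almost surely invertible and $XU$ has the same law as $X$ for every unitary $U$.

Third, for $|\tau-s|\leq s$, let $W$ be the Brownian motion in $M_N(\C)$ with
\begin{equation}\label{ItoRules}
\begin{aligned}
\Tr(M\,dW)\,\overline{\Tr(M'\,dW)}&=\tfrac sN\Tr(MM'^*)\,dr,\\
\Tr(M\,dW)\,\Tr(M'\,dW)&=\tfrac{s-\tau}N\Tr(MM')\,dr,
\end{aligned}
\end{equation}
and consider the equation
\begin{equation}\label{SDE}
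dX_r=X_r\left(i\,dW-\tfrac12(s-\tau)\,dr\right).
\end{equation}
We let $B^N_{s,\tau}$ be the solution at $r=1$ when $X_0=I$. Let $U^N$ be deterministic unitary matrices whose eigenvalue measures converge to a measure $\mu_0$.

Brailovskaya, Cook, Kemp, and Parraud \cite[Theorem 1.1]{BCKP} prove that the eigenvalue measure of $U^NB^N_{s,\tau}$ converges almost surely to the Brown measure of its free limit $ub_{s,\tau}$. According to \cite[Theorems 3.3 and 7.8]{HH}, for $\tau\neq0$ this measure lives on the domain
\[
\Sigma_{s,\tau}=\left\{e^{v\tau}e^{i\delta}\,:\,v_1(\delta)<v<v_2(\delta)\right\},
\]
where $v_1\leq v_2$ are continuous functions determined by $s$, $\tau$, and $\mu_0$.

\subsection{Main results}\label{main.sec}

Vague convergence on an open set means convergence against continuous functions with compact support in that set.

\begin{theorem}\label{iid.thm}
Let $X^N=A^N+Z^N$, with entries as in (\ref{entries}).
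\begin{enumerate}
\item The measure $\E\Ov_{X^N}$ has a density $\Omega^N$, given by (\ref{rowOverlap}), that is bounded by a constant depending only on the law of $\xi$.
\item If $A^N=0$, then $\Omega^N\to\frac1\pi(1-|z|^2)_+$ in $L^1_{\mathrm{loc}}(\C)$.
\item Suppose $A^N$ converges to $a$. If $\xi$ is Gaussian, then $\Omega^N(z)\to\eta(z)^2/\pi$ for every $z\in\C$. If $\xi$ has any rotation-invariant law, then $\Omega^N\to\eta^2/\pi$ vaguely on the set $\{\eta>0\}$.
\end{enumerate}
\end{theorem}

The matrices $A^N$ need not be normal. For complex entries, Point 1 removes the factor $N^{o(1)}$ from the bound in \cite{EJ}, and Points 2 and 3 identify the constant.

\begin{theorem}\label{iso.thm}
An isotropic matrix almost surely has simple eigenvalues, and the following hold.
\begin{enumerate}
\item Put $\ell_j=\log|\lambda_j|^2$. For every $N$ and every Borel function $\chi\geq0$ on $\R$,
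\begin{equation}\label{exact}
\E\sum_j(O_j-1)\chi(\ell_j)=\E\sum_{j<k}\frac{|\lambda_j|^2-|\lambda_k|^2}{|\lambda_j-\lambda_k|^2}\int_{\ell_k}^{\ell_j}\chi(\ell)\,d\ell .
\end{equation}
\item Suppose the matrices $X^N$ are isotropic and $\mu_{X^N}$ converges weakly in probability to a deterministic probability measure $\mu$. Then $\E\Ov_{X^N}$ converges vaguely on $\C\setminus\{0\}$ to the density (\ref{BNSTformula}), with $F(r)=\mu(\{|z|\leq r\})$.
\end{enumerate}
\end{theorem}

The right-hand side of (\ref{exact}) contains no eigenvectors. Point 2 requires neither a density nor a moment bound, so it applies whenever a single ring theorem does.

\begin{theorem}\label{BM.thm}
Suppose $|\tau-s|<s$ and $X^N=U^NB^N_{s,\tau}$. Then $\E\Ov_{X^N}$ converges vaguely on $\C\setminus\{0\}$ to the density
\begin{equation}\label{parabola}
\Omega_{s,\tau}(z)=\frac{(v-v_1(\delta))_+\,(v_2(\delta)-v)_+}{\pi|z|^2},\qquad z=e^{v\tau}e^{i\delta}.
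\end{equation}
This density agrees with (\ref{overlapFormula}) off the boundary of $\Sigma_{s,\tau}$.
\end{theorem}

\section{The PDE for finite $N$}

\subsection{The main result}

The following proposition is the finite-$N$ form of (\ref{introPDE}).

\begin{proposition}\label{PDE.prop}
Suppose $X_r$ solves (\ref{SDE}), starts in $GL(N;\C)$, and almost surely has simple eigenvalues for all $r\geq0$. Let $f$ be a real $C^2$ function on $\C\setminus\{0\}$. Then $\int f\,d\mu_{X_r}$ is a continuous local martingale plus the time integral of
\begin{equation}\label{drift}
s\int\vartheta\bar\vartheta f\,d\Ov_{X_r}-\re\bigg\{\frac{s-\tau}{N^2}\bigg[\sum_j\vartheta^2f(\lambda_j)+\sum_{j<k}\big(\vartheta f(\lambda_j)-\vartheta f(\lambda_k)\big)\frac{\lambda_j+\lambda_k}{\lambda_j-\lambda_k}\bigg]\bigg\}.
\end{equation}
\end{proposition}

To compare with (\ref{introPDE}), take $f=\psi*\log|\cdot|^2$. Then $\int f\,d\mu_X=\int\psi S_0\,d^2z$ and $\vartheta\bar\vartheta f=\pi|z|^2\psi$. Thus $\pi\Ov_X$ stands exactly where $\frac14(\partial S/\partial\varepsilon)^2$ does.

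\begin{proof}
A simple eigenvalue is locally a holomorphic function of the matrix, with
\[
\lambda_j(X+E)=\lambda_j+\Tr(\Pi_jE)+\sum_{k\neq j}\frac{\Tr(\Pi_jE\Pi_kE)}{\lambda_j-\lambda_k}+O(\|E\|^3).
\]
The rules (\ref{ItoRules}) give $\Tr(\Pi_j\,dW\,\Pi_k\,dW)=(s-\tau)\,dr/N$. Since $\Pi_jX=\lambda_j\Pi_j$, we obtain
\[
d\lambda_j=i\lambda_j\Tr(\Pi_j\,dW)-(s-\tau)\bigg[\frac{\lambda_j}2+\frac1N\sum_{k\neq j}\frac{\lambda_j\lambda_k}{\lambda_j-\lambda_k}\bigg]dr,
\]
and therefore
\[
(d\lambda_j)^2=-\frac{s-\tau}N\lambda_j^2\,dr,\qquad d\lambda_j\,d\bar\lambda_j=\frac sN|\lambda_j|^2O_j\,dr .
\]
We insert these expressions into
\[
df=\re\left[2\,\partial f\,d\lambda+\partial^2f\,(d\lambda)^2\right]+\partial\bar\partial f\,d\lambda\,d\bar\lambda
\]
and average over $j$. The result takes the form (\ref{drift}) after we use
\[
\frac{2\lambda_k}{\lambda_j-\lambda_k}=\frac{\lambda_j+\lambda_k}{\lambda_j-\lambda_k}-1,\qquad\vartheta^2f=z^2\partial^2f+\vartheta f .\qedhere
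\]
\end{proof}

\subsection{Convexity in the variance}

Suppose $Y(w)$ is a holomorphic family of matrices, or of elements of a tracial von Neumann algebra. Differentiating twice gives
\begin{equation}\label{Levi}
\frac{\partial^2}{\partial w\,\partial\bar w}\tr\log(Y^*Y+\varepsilon^2)=\varepsilon^2\tr\left[(Y^*Y+\varepsilon^2)^{-1}Y'^*(YY^*+\varepsilon^2)^{-1}Y'\right]\geq0 .
\end{equation}

\begin{lemma}\label{convex.lem}
Suppose $Y(w)$ is a possibly random entire function of $w$ with $\E\|Y(w)\|<\infty$, and that its law (or $*$-distribution) depends only on $t=|w|^2$. Then for each $\varepsilon\geq0$, the quantity $\E\tr\log(Y^*Y+\varepsilon^2)$ is a nondecreasing convex function of $\log t$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$, the function in (\ref{Levi}) is subharmonic, so its mean over the circle $|w|^2=t$ is nondecreasing and convex in $\log t$. We take expectations and then let $\varepsilon$ decrease to zero.
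\end{proof}

We will use the lemma together with a standard fact: if convex functions converge pointwise on an interval, their derivatives converge at each interior point where the limit is differentiable.

\section{Isotropic matrices}

\subsection{Outline}

When $(s,\tau)=(1,0)$, equation (\ref{SDE}) multiplies the initial matrix by a unitary Brownian motion. An isotropic law is stationary for this motion, so the drift (\ref{drift}) should have mean zero. This statement is the identity (\ref{exact}). To justify it, we must know that eigenvalues do not collide.

\subsection{Details}

\begin{lemma}\label{polar.lem}
Let $D$ be a positive definite diagonal matrix that is not scalar. Let $U_r$ be Brownian motion in $U(N)$, started from Haar measure. Then almost surely $DU_r$ has simple eigenvalues for all $r\geq0$.
\end{lemma}

\begin{proof}
Let $V_\pm$ be the set of $g\in GL(N;\C)$ for which $D^{\pm1}g$ has a repeated eigenvalue. The invertible matrices with a repeated eigenvalue are the conjugates of the triangular ones whose first two diagonal entries agree. Each $V_\pm$ is therefore an irreducible hypersurface.

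The two hypersurfaces are different. To see this, suppose $D_{11}\neq D_{22}$, and take $M$ diagonal with $M_{11}=M_{22}$ and otherwise generic. Then $D^{-1}M$ lies in $V_+$ but not in $V_-$. It follows that $V_+\cap V_-$ has complex codimension at least two.

If $U$ is unitary, the inverse of $(DU)^*$ is $D^{-1}U$. Hence $V_+\cap U(N)$ is contained in $V_+\cap V_-$. Since $U(N)$ is a real form of $GL(N;\C)$, the real algebraic set $V_+\cap U(N)$ has real codimension at least two in $U(N)$. It is thus a finite union of submanifolds of codimension at least two, and Brownian motion does not hit such a set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso.thm}]
Eigenvalues and overlaps are unchanged by unitary conjugation. By conditioning on the singular values, we may therefore assume in Point 1 that $X=DU$, with $D$ fixed and $U$ Haar distributed. If $D$ is scalar, the eigenvalues are almost surely simple and both sides of (\ref{exact}) vanish.

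Otherwise, we apply Proposition \ref{PDE.prop} to $X_r=DU_r$. Let $\chi\geq0$ be continuous, choose $G$ with $G''=\chi$, and put $f(z)=G(\log|z|^2)$. Then $\vartheta f=G'$ and $\vartheta^2f=\vartheta\bar\vartheta f=\chi$, all evaluated at $\log|z|^2$. The drift is thus $N^{-2}$ times
\begin{equation}\label{isoDrift}
\sum_j(O_j-1)\chi(\ell_j)-\sum_{j<k}K(\lambda_j,\lambda_k),\qquad
K(z,z')=\frac{|z|^2-|z'|^2}{|z-z'|^2}\int_{\ell'}^{\ell}\chi,
\end{equation}
where $\ell=\log|z|^2$ and $\ell'=\log|z'|^2$. Since $|z-z'|\geq\big||z|-|z'|\big|$, we have
\begin{equation}\label{Kbound}
0\leq K(z,z')\leq\coth\Big(\frac{|\ell-\ell'|}4\Big)\,\Big|\int_{\ell'}^{\ell}\chi\Big| .
\end{equation}

The eigenvalues of $DU_r$ remain in a fixed compact annulus, on which $f$ and $K$ are bounded. We stop the local martingale along a localizing sequence and take expectations. We then remove the stopping, using monotone convergence for the first sum in (\ref{isoDrift}), which is nonnegative, and bounded convergence for the remaining terms. Since $X_r$ is stationary, (\ref{isoDrift}) has mean zero. This proves (\ref{exact}) for continuous $\chi$. For fixed $D$, each side of (\ref{exact}) is the integral of $\chi$ against a finite measure, so the identity extends to Borel functions.

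For Point 2, take $\chi\geq0$ continuous with compact support, and set $K=0$ on the diagonal. By (\ref{Kbound}), $K$ is bounded on $\C^2$, and it is continuous except at points $z=z'\neq0$. The measure $\mu$ is rotation invariant, because $e^{i\theta}X^N$ has the same law as $X^N$. Hence $\mu\times\mu$ gives no mass to those points. Dividing (\ref{exact}) by $N^2$, we obtain
\[
\E\int\chi(\log|z|^2)\,d\Ov_{X^N}\longrightarrow\frac12\iint K\,d\mu\,d\mu .
\]

The first factor in $K$ is a Poisson kernel, whose angular average is the sign of $\ell-\ell'$. The limit is therefore
\[
\frac12\iint\Big|\int_{\ell'}^{\ell}\chi\Big|\,d\mu\,d\mu=\int_\R\chi(\ell)\,F(e^{\ell/2})\big(1-F(e^{\ell/2})\big)\,d\ell .
\]
This is the integral of $\chi(\log|z|^2)$ against (\ref{BNSTformula}). Since $\E\Ov_{X^N}$ is rotation invariant, radial test functions suffice.
\end{proof}

\section{Independent entries}

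\subsection{Outline}

The additive counterpart of (\ref{introPDE}) is $\partial S/\partial t=\frac14(\partial S/\partial\varepsilon)^2$, where $t$ is the variance of the noise. For the model $A+\sqrt t\,Z$ at $t=1$, it suggests the relation
\begin{equation}\label{addPDE}
\pi\Omega^N(z)\approx\E\tr\left[Z(A+Z-z)^{-1}\right].
\end{equation}
We will express both sides of (\ref{addPDE}) in terms of one weighted sum of the entries of a row. The two expressions agree exactly when that sum is Gaussian, and they nearly agree when its weights are all small. We omit the superscript $N$ from matrices.

\subsection{Two formulas from one row}

Fix $z$ and put $Y=A+Z-z$. Let $n_p$ be a unit vector annihilated by every row of $Y$ except the $p$th. Almost surely it is unique up to a phase, which we choose without reference to the $p$th row, and all its coordinates are nonzero. Define
\[
\gamma_p=\sum_q\xi_{pq}\,n_p(q),\qquad\beta_p=-\sqrt N\,\big((A-z)n_p\big)(p),
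\]
so that $Yn_p=N^{-1/2}(\gamma_p-\beta_p)e_p$. Given the other rows, $\beta_p$ is fixed and $\gamma_p$ has the density $\rho_{n_p}$. This density is continuous, being the convolution of a bounded function and an integrable one.

\begin{proposition}\label{row.prop}
The measure $\E\Ov_{A+Z}$ has the density
\begin{equation}\label{rowOverlap}
\Omega^N(z)=\frac1N\sum_p\E\,\rho_{n_p}(\beta_p).
\end{equation}
Furthermore,
\begin{equation}\label{rowTrace}
\tr\left[ZY^{-1}\right]=\frac1N\sum_p\frac{\gamma_p}{\gamma_p-\beta_p}.
\end{equation}
\end{proposition}

\begin{proof}
The $p$th column of $Y^{-1}$ is $\sqrt N\,n_p/(\gamma_p-\beta_p)$, which gives (\ref{rowTrace}).

For (\ref{rowOverlap}), we use the second expression in (\ref{Odef}). The eigenvalues are almost surely simple, because the entries have a density. Freeze all entries of $Z$ except $\zeta=Z_{pq}$, whose density is $h(\zeta)=N\rho(\sqrt N\zeta)$. Then $\det Y=\alpha_1(z)\zeta+\alpha_0(z)$, where almost surely $\alpha_1\not\equiv0$, and $\deg\alpha_1<\deg\alpha_0$.

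The common zeros of $\alpha_0$ and $\alpha_1$ are eigenvalues that do not depend on $\zeta$. The other eigenvalues are the preimages of $\zeta$ under the rational function $R=-\alpha_0/\alpha_1$, and they satisfy $\partial\lambda/\partial\zeta=1/R'(\lambda)$. For $\psi\geq0$, the change of variables $\zeta=R(z)$ gives
\[
\int\sum_j\psi(\lambda_j)\Big|\frac{\partial\lambda_j}{\partial\zeta}\Big|^2h(\zeta)\,d^2\zeta=\int\psi(z)\,h(R(z))\,d^2z .
\]

Now $R(z)$ is the value of $Z_{pq}$ at which $\gamma_p=\beta_p$. That is,
\[
\sqrt N\,R(z)=\frac1{n_p(q)}\Big(\beta_p-\sum_{q'\neq q}\xi_{pq'}n_p(q')\Big).
\]
Averaging $h(R(z))$ over the rest of the $p$th row thus gives $N|n_p(q)|^2\rho_{n_p}(\beta_p)$. We sum over $q$ and $p$ and divide by $N^2$.
\end{proof}

The proof of the next lemma is deferred to Appendix \ref{local.app}.

\begin{lemma}\label{local.lem}
There are a constant $C$ and a bounded nondecreasing function $\omega$ with $\omega(0^+)=0$, depending only on the law of $\xi$, with the following property. For every unit vector $n$, of any dimension, and every $\beta\in\C$, the variable $\gamma=\sum_qn(q)\xi_q$ satisfies
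\[
\|\rho_n\|_\infty\leq C,\qquad\E\Big|\frac\gamma{\gamma-\beta}\Big|\leq C,\qquad\Big|\pi\rho_n(\beta)-\E\frac\gamma{\gamma-\beta}\Big|\leq\omega(\|n\|_\infty).
\]
If $\xi$ is Gaussian, we may take $\omega=0$.
\end{lemma}

Point 1 of Theorem \ref{iid.thm} follows at once from the first bound. The third bound gives a precise form of (\ref{addPDE}):
\begin{equation}\label{approxPDE}
\left|\pi\Omega^N(z)-\E\tr\left[ZY^{-1}\right]\right|\leq\frac1N\sum_p\E\,\omega(\|n_p\|_\infty).
\end{equation}

\subsection{Inside the domain}

We use two known results. The first is that, if $A^N$ converges to $a$, the singular value distribution of $Y$ converges almost surely to the law $\nu_z$ of $|a+\mathsf c-z|$ \cite{DS}. The second is the distance estimate of Tao and Vu \cite[Proposition 5.1]{TV}: if a vector in $\C^m$ has i.i.d.\ entries of mean zero and variance one, its distance to a fixed subspace of codimension $k\geq m^{0.99}$ exceeds $\sqrt k/2$, except with probability $O(\exp(-m^{0.01}))$.

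\begin{lemma}\label{deloc.lem}
If $A^N$ converges to $a$ and $\eta(z)>0$, then the right-hand side of (\ref{approxPDE}) tends to zero.
\end{lemma}

\begin{proof}
By (\ref{HopfLax}), the integral $\int\varepsilon(\sigma^2+\varepsilon^2)^{-1}d\nu_z(\sigma)$ tends to $\eta(z)>0$. Hence $\nu_z([0,\varepsilon))$ is not $o(\varepsilon)$. There is thus some $\kappa>0$ such that $\nu_z([0,\varepsilon))>\kappa\varepsilon$ for arbitrarily small $\varepsilon$. Fix such an $\varepsilon$. With probability tending to one, $Y$ has at least $\kappa\varepsilon N+2$ singular values in $[0,\varepsilon]$.

Fix $p$ and delete the $p$th row of $Y$. Let $y_q$ be the $q$th column of the resulting matrix, and let $Y_q$ be the square matrix formed by the other columns. Let $P_q$ project onto the left singular vectors of $Y_q$ with singular value at most $\varepsilon$. On the event above, interlacing shows that every $P_q$ has rank at least $\kappa\varepsilon N+1$. Since $n_p(q)y_q$ is minus the image under $Y_q$ of the other coordinates of $n_p$, we have
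\[
|n_p(q)|\,\|P_qy_q\|\leq\varepsilon .
\]

The vector $y_q$ is independent of $P_q$. We apply the distance estimate to $\sqrt N(y_q-\E y_q)$ and the subspace $\ker P_q+\C\,\E y_q$, and take a union bound over $q$. With probability tending to one, uniformly in $p$, we obtain $\|P_qy_q\|\geq\sqrt{\kappa\varepsilon}/2$ for all $q$. In that case $\|n_p\|_\infty\leq2\sqrt{\varepsilon/\kappa}$. Finally, we let $\varepsilon$ tend to zero.
\end{proof}

\subsection{Outside the disk}

When $A=0$ and $|z|>1$, the vectors $n_p$ are not delocalized, and we argue differently. We use a theorem of Bordenave, Chafa\"i, and Garc\'ia-Zelada \cite{BCG}: for i.i.d.\ entries of mean zero and variance one, $\det(I-wZ^N)$ converges in law, locally uniformly in $|w|<1$, to a random holomorphic function with no zeros.

\begin{lemma}\label{outside.lem}
If $A=0$ and $|z|>1$, then $\Omega^N(z)\to0$.
\end{lemma}

\begin{proof}
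By symmetry, $\Omega^N(z)=\E\rho_{n_1}(\beta_1)$. After deleting the first row of $Z$, write what remains as $(x\ \ Z')$, where $x$ is a column. Then
\[
n_1=\frac{(1,y)}{\sqrt{1+\|y\|^2}},\qquad y=(z-Z')^{-1}x,\qquad\beta_1=\sqrt N\,z\,n_1(1).
\]
We claim that both $\|y\|$ and $1/\|y\|$ are tight.

For $1/\|y\|$, we note that $\|x\|^2\leq\|y\|\,\|(z-Z')^*x\|$. Here $\|x\|\to1$ in probability, while $\E\|(z-Z')^*x\|^2\leq|z|^2+1$.

For $\|y\|$, we expand $\det(z-Z')$ into multilinear monomials in the entries of $Z'$. Distinct monomials are orthogonal. There are at most $N^k$ of degree $k$, each with second moment $N^{-k}$ and with a coefficient of modulus $|z|^{N-1-k}$. The entries of the adjugate of $z-Z'$ are, up to sign, the partial derivatives of the determinant. Hence
\[
\E\left[|\det(I-Z'/z)|^2\,\|y\|^2\right]=\frac{|z|^{-2(N-1)}}N\sum_{p,q}\E\Big|\frac{\partial\det(z-Z')}{\partial Z'_{pq}}\Big|^2\leq\sum_{k\geq1}k|z|^{-2k}.
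\]
By the cited theorem, $1/|\det(I-Z'/z)|$ is tight, and the claim follows.

Now split $\gamma_1$ into its first term and the sum of the others. By Lemma \ref{local.lem}, the conditional densities of the two parts are bounded by $C/|n_1(1)|^2$ and $C/(1-|n_1(1)|^2)$. If their sum equals $\beta_1$, one of them has modulus at least $|\beta_1|/2$. Chebyshev's inequality therefore gives
\[
\rho_{n_1}(\beta_1)\leq\frac{4C}{|\beta_1|^2}\left(\frac1{|n_1(1)|^2}+\frac1{1-|n_1(1)|^2}\right).
\]
By the claim, this tends to zero in probability. Since $\rho_{n_1}\leq C$, its mean also tends to zero.
\end{proof}

\begin{proof}[Proof of Point 2 of Theorem \ref{iid.thm}]
When $A=0$, we have
\[
\E\tr[ZY^{-1}]=1-z\int\frac{d\,\E\mu_Z(\lambda)}{z-\lambda}.
\]
By the circular law \cite{TV}, the integral converges in $L^1_{\mathrm{loc}}$ to the Cauchy transform of the uniform measure on the disk, which is $\bar z$ for $|z|<1$. We now use (\ref{approxPDE}) and Lemma \ref{deloc.lem} inside the disk, and Lemma \ref{outside.lem} outside it. The bound in Point 1 allows us to apply bounded convergence in $z$.
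\end{proof}

\subsection{The Hamilton--Jacobi analysis}

We now suppose that $A^N$ converges to $a$ and that $\xi$ is rotation invariant. Put $Y_t=A+\sqrt t\,Z-z$ and
\[
S^N(t,z,\varepsilon)=\E\tr\log(Y_t^*Y_t+\varepsilon^2).
\]
The value at $\varepsilon=0$ is finite for $t>0$, because the entries have a bounded density. By Lemma \ref{convex.lem}, it is a convex function of $\log t$.

We apply (\ref{rowTrace}) to $Y_t/\sqrt t$. For rotation-invariant $\gamma$, the mean of $\gamma/(\gamma-\beta)$ is $\Prob(|\gamma|>|\beta|)$, so that
\begin{equation}\label{tDeriv}
t\,\frac{\partial S^N}{\partial t}(t,z,0)=\E\tr\left[\sqrt t\,ZY_t^{-1}\right]=\frac1N\sum_p\Prob(|\gamma_p|>|\beta_p|).
\end{equation}
The second bound in Lemma \ref{local.lem} justifies this identity in integrated form. The last expression is continuous in $t$, by bounded convergence, so (\ref{tDeriv}) holds for every $t>0$.

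The function $u$ in (\ref{HopfLax}) is the Legendre transform, in the variable $1/t$, of a strictly concave function of $\eta^2$. It is therefore continuously differentiable in $t$, with
\begin{equation}\label{uDeriv}
\frac{\partial u}{\partial t}=\frac{\eta_t^2}{t^2}\leq\frac1t .
\end{equation}

\begin{proposition}\label{HJ.prop}
If $\xi$ is Gaussian, then $S^N(t,z,0)\to u(t,z)$ for all $t>0$ and $z\in\C$.
\end{proposition}

\begin{proof}
Let $\varepsilon>0$. We use the heat equation for $\sqrt t\,Z$ and sum (\ref{Levi}) over the matrix units. Since $Y_t^*Y_t$ and $Y_tY_t^*$ have the same spectrum, this gives
\[
\frac{\partial S^N}{\partial t}=\E\left[\left(\varepsilon\tr(Y_t^*Y_t+\varepsilon^2)^{-1}\right)^2\right]\geq\frac14\Big(\frac{\partial S^N}{\partial\varepsilon}\Big)^2 .
\]
Thus $S^N$ is a supersolution of the Hamilton--Jacobi equation for every $N$.

Fix $\varepsilon_0>0$ and follow the line $r\mapsto(r,\varepsilon_0(1-r/t))$, which reaches $\varepsilon=0$ at time $t$. Writing $p=\partial S^N/\partial\varepsilon$, we see that the derivative of $S^N$ along this line is at least
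\[
\frac{p^2}4-\frac{\varepsilon_0p}t\geq-\frac{\varepsilon_0^2}{t^2}.
\]
Since $S^N$ increases with $\varepsilon$, it follows that $S^N(t,z,\varepsilon)\geq S^N(0,z,\varepsilon_0)-\varepsilon_0^2/t$ for every $\varepsilon>0$. Hence
\begin{equation}\label{lower}
S^N(t,z,0)\geq\tr\log\left(|A-z|^2+\varepsilon_0^2\right)-\frac{\varepsilon_0^2}t .
\end{equation}
Letting $N\to\infty$ and optimizing over $\varepsilon_0$ gives $\liminf S^N(t,z,0)\geq u(t,z)$.

In the other direction, $S^N(t,z,0)\leq S^N(t,z,\varepsilon)$. The right-hand side converges to the regularized potential of $a+\sqrt t\,\mathsf c$, which decreases to $u(t,z)$ as $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Point 3 of Theorem \ref{iid.thm}]
Suppose first that $\xi$ is Gaussian. By (\ref{approxPDE}) with $\omega=0$, the value of (\ref{tDeriv}) at $t=1$ is exactly $\pi\Omega^N(z)$. By convexity, Proposition \ref{HJ.prop}, and (\ref{uDeriv}), it converges to $\eta(z)^2$.

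In general, take $\psi\geq0$ smooth with compact support in $\{\eta>0\}$, and put $f=\psi*\log|\cdot|^2$. Then
\[
H_N(t):=\int\psi(z)S^N(t,z,0)\,d^2z=\E\int f\,d\mu_{A+\sqrt t\,Z}.
\]
In the Gaussian case, $H_N(t)\to\int\psi u\,d^2z$ by Proposition \ref{HJ.prop}, with (\ref{lower}) supplying the domination.

The universality principle of \cite{TV} states that changing the law of $\xi$ changes $\mu_{A+\sqrt t\,Z}$ by an amount tending weakly to zero in probability. Since $|f(z)|\leq C(1+|z|)$ and the eigenvalue measures have bounded mean second moment, $H_N(t)$ has the same limit for every $\xi$. Convexity now gives $H_N'(1)\to\int\psi\eta^2\,d^2z$. By (\ref{tDeriv}), (\ref{approxPDE}), and Lemma \ref{deloc.lem}, the difference $H_N'(1)-\pi\int\psi\,\Omega^N d^2z$ tends to zero.
\end{proof}

\section{Brownian motion in $GL(N;\C)$}

\subsection{Outline}

We now deform in the direction $\tau=s$, for which the second term in (\ref{drift}) is absent. Choose $t_0>0$ with $|\tau-s|<s-t_0$, and set
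\[
(s_t,\tau_t)=(s-t_0+t,\ \tau-t_0+t),\qquad t\geq0 .
\]
Let $G_t$ solve (\ref{SDE}) with parameters $(1,1)$ and $G_0=I$, independently of $B^N_{s_0,\tau_0}$, and put
\[
X_t=U^NB^N_{s_0,\tau_0}G_t .
\]
The generators of the motions (\ref{SDE}) are linear in $(s,\tau)$ and commute with one another; see \cite[Corollary 5.7]{DHKcomplex} and the beginning of Appendix A in \cite{HH}. Consequently, $X_t$ has the law of $U^NB^N_{s_t,\tau_t}$. The model in Theorem \ref{BM.thm} corresponds to $t=t_0$.

Fix a smooth function $\psi\geq0$ with compact support in $\C\setminus\{0\}$, let $f=\psi*\log|\cdot|^2$, and define
\[
H_N(t)=\E\int f\,d\mu_{X_t},\qquad H(t)=\int\psi(z)S_0(t,z)\,d^2z .
\]
Here $S(t,z,\varepsilon)$ and $S_0(t,z)$ are the potentials of $ub_{s_t,\tau_t}$. We will identify $H_N'$ with the mean overlap and $H'$ with (\ref{parabola}), and then use convexity.

\subsection{Details}

\begin{lemma}\label{HN.lem}
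The function $H_N$ is convex in $\log t$, and for every $t>0$,
\[
H_N'(t)=\pi\,\E\int|z|^2\psi\,d\Ov_{X_t}.
\]
\end{lemma}

\begin{proof}
Let $I_k$ be the $k$-fold iterated It\^o integral over $[0,1]$ of the noise driving $G$. Since $\E\tr(I_k^*I_k)=1/k!$, the series $\sum_k(iw)^kI_k$ is almost surely entire in $w$. Its value at $w$ has the law of $G_{|w|^2}$. Lemma \ref{convex.lem} now gives the convexity.

The law of $X_0$ has a density, because $|\tau_0-s_0|<s_0$ makes the generator elliptic. The discriminant of $X_t$ is a conformal local martingale with a nonzero initial value, so it never vanishes. We may thus apply Proposition \ref{PDE.prop}. Put $o(X)=\pi\int|z|^2\psi\,d\Ov_X\geq0$. We localize, and use that $|\int f\,d\mu_X|\leq C(1+\|X\|)$ and that $\sup_{t\leq T}\|X_t\|$ is integrable. This gives
\[
H_N(T)-H_N(0)=\int_0^T\E\,o(X_t)\,dt .
\]

It remains to show that the integrand is continuous for $t>0$. The functions
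\[
U_m(t,g)=\E\min\big(o(X_0\,g\,G_t),\,m\big)
\]
are bounded solutions of a heat equation on $GL(N;\C)$, and they increase with $m$. We apply the local parabolic Harnack inequality to their differences. For $0<t_1<T$, it gives
\[
\sup_{t_1\leq t\leq T}\big(\E\,o(X_t)-U_m(t,I)\big)\leq C\int_{T+1}^{T+2}\big(\E\,o(X_t)-U_m(t,I)\big)\,dt .
\]
The right-hand side tends to zero, so $\E\,o(X_t)$ is a locally uniform limit of continuous functions.
\end{proof}

\begin{lemma}\label{momentum.lem}
If $z\neq0$ is not on the boundary of $\Sigma_{s,\tau}$, then the potential of $ub_{s,\tau}$ satisfies
\[
\lim_{\varepsilon\to0^+}\frac{|z|^2}4\Big(\frac{\partial S}{\partial\varepsilon}\Big)^2=(v-v_1(\delta))_+(v_2(\delta)-v)_+ ,
\]
and $\nabla_zS$ remains bounded as $\varepsilon\to0^+$.
\end{lemma}

\begin{proof}
Outside the closure of the domain, $S$ has an analytic extension that is even in $\varepsilon$ \cite[Proposition 6.3]{HH}, so both sides are zero.

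Inside the domain, $S$ has a $C^1$ extension across $\varepsilon=0$ \cite[Theorem 7.6]{HH}. We may therefore compute the limit along characteristic curves. Let $\mu_s$ be the law of the unitary element $ub_{s,0}$, and let $m_s$ be its density with respect to $d\phi/(2\pi)$. By Theorem 7.2 and the proof of Theorem 7.5 in \cite{HH}, there are $\phi$ and $c\in\R$ with the following property. As $\varepsilon_0\to0^+$, the endpoint $(z(\tau),\varepsilon(\tau))$ of the characteristic starting from $(z_0,\varepsilon_0)$, with $z_0=(1+c\varepsilon_0)e^{i\phi}$, tends to $(z,0)$. Moreover,
\begin{equation}\label{vOfc}
v-v_1=\frac{m_s(\phi)}2\Big(1+\frac c{\sqrt{1+c^2}}\Big),\qquad v_2-v_1=m_s(\phi).
\end{equation}

Along a characteristic, both $\varepsilon\,\partial S/\partial\varepsilon$ and $\varepsilon/|z|$ are constant \cite[Theorem 5.1]{HH}. Hence so is $|z|\,\partial S/\partial\varepsilon$. Its initial value is
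\[
|z_0|\int\frac{2\varepsilon_0\,d\mu_s(\zeta)}{|\zeta-z_0|^2+\varepsilon_0^2},
\]
which tends to
\[
\frac{m_s(\phi)}{2\pi}\int_\R\frac{2\,dy}{y^2+1+c^2}=\frac{m_s(\phi)}{\sqrt{1+c^2}} .
\]
By (\ref{vOfc}), one quarter of the square of this number is $(v-v_1)(v_2-v)$.
\end{proof}

\begin{lemma}\label{H.lem}
The function $H$ is continuously differentiable for $t>0$, with
\[
H'(t)=\pi\int|z|^2\psi\,\Omega_{s_t,\tau_t}\,d^2z .
\]
\end{lemma}

\begin{proof}
For $\varepsilon>0$ and $z=x+iy$, Theorem 4.4 and Remark 4.5 of \cite{HH} give
\[
\frac{\partial S}{\partial t}=\frac{|z|^2-\varepsilon^2}4\Big(\frac{\partial S}{\partial\varepsilon}\Big)^2+\frac\varepsilon2\,\frac{\partial S}{\partial\varepsilon}\Big(1-x\frac{\partial S}{\partial x}-y\frac{\partial S}{\partial y}\Big).
\]
The boundary of the domain lies in two graphs and has area zero. By Lemma \ref{momentum.lem}, $\partial S/\partial t$ therefore tends to $\pi|z|^2\Omega_{s_t,\tau_t}$ for almost every $z$.

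The free Brownian motions factor in the same way as $X_t$ \cite[Theorem 4.3]{HH}. Their iterated integrals have norm at most $C^k/\sqrt{k!}$, by the free Burkholder--Davis--Gundy inequality. Lemma \ref{convex.lem} thus shows that $S$ is nondecreasing and convex in $\log t$. For $\varepsilon\leq1$, and for $(t,z)$ in a compact set with $t>0$, we get
\[
0\leq t\frac{\partial S}{\partial t}\leq\frac{S(2t,z,\varepsilon)-S(t,z,\varepsilon)}{\log2}\leq C\big(1+|S_0(t,z)|\big).
\]
The last function is locally integrable in $(t,z)$. Dominated convergence now gives the claimed formula in integrated form.

Finally, we check that $v_1$ and $v_2$ depend continuously on $(s,\tau)$, so that the integrand is continuous in $t$. In \cite[Section 3]{HH}, the two boundary curves are parametrized as $f_{s-\tau}(r_s(\theta)^{\pm1}e^{i\theta})$. Here $f_\beta(z)=ze^{\beta J(z)/2}$, and the Herglotz transform $J$ of $\mu_0$ is continuous on the complement of each $\Sigma_{s',s'}$. The radius $r_s(\theta)$ is the inverse, truncated at $1$, of a continuous decreasing function of the radius. It is thus continuous and monotone in $s$. It is also continuous in $\theta$, and hence jointly continuous. The parametrization is therefore jointly continuous in $(s,\tau,\theta)$. Its $\delta$-coordinate is strictly increasing in $\theta$ \cite[Theorem 3.3]{HH}, so $v_1$ and $v_2$ are jointly continuous in $(s,\tau,\delta)$.
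\end{proof}

\begin{proof}[Proof of Theorem \ref{BM.thm}]
We have $|f(z)|\leq C(1+|z|)$ and
\[
\E\int|z|^2d\mu_{X_t}\leq\E\tr(X_t^*X_t)=e^{\re\tau_t}.
\]
The convergence theorem of \cite{BCKP} therefore gives $H_N(t)\to H(t)$ for every $t>0$. By convexity and Lemma \ref{H.lem}, $H_N'(t_0)\to H'(t_0)$. In view of Lemma \ref{HN.lem}, this is the asserted vague convergence. The last statement of the theorem is Lemma \ref{momentum.lem}.
\end{proof}

\subsection{Relating different values of $\tau$}

Hall and Ho construct a map $\Phi_{s,\tau}:\Sigma_{s,s}\to\Sigma_{s,\tau}$ that pushes one Brown measure forward to the other \cite[Theorem 8.2]{HH}. The overlaps transform differently. Their density in logarithmic coordinates is carried along as a function, with no Jacobian factor.

\begin{corollary}
Suppose $|\tau-s|<s$. Let $z=re^{i\theta}$ be a point of $\Sigma_{s,s}$, so that $r_s(\theta)<r<1/r_s(\theta)$, and let $z'=\Phi_{s,\tau}(z)$. Then
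\[
|z'|^2\,\Omega_{s,\tau}(z')=|z|^2\,\Omega_{s,s}(z)=\frac{(\log r_s(\theta))^2-(\log r)^2}{\pi s^2}.
\]
\end{corollary}

\begin{proof}
By Proposition 8.3 of \cite{HH}, the coordinates of $z'$ satisfy
\[
v-v_1=\frac1s\log\frac r{r_s(\theta)},\qquad v_2-v_1=-\frac2s\log r_s(\theta).
\]
Neither expression depends on $\tau$, and we substitute them into (\ref{parabola}).
\end{proof}

\appendix
\section{A local limit theorem}\label{local.app}

We prove Lemma \ref{local.lem}. The use of H\"older's inequality below is a standard way of bounding the density of a weighted sum; see \cite{RV2}.

\begin{proof}
Let $\varphi(u)=\E e^{i\re(\bar u\xi)}$. By (\ref{entries}), $\varphi(u)=1-|u|^2/4+o(|u|^2)$. Since $\xi$ has a bounded density, $\varphi$ belongs to $L^2(\C)$, and $|\varphi(u)|\leq\exp(-c\min(|u|^2,1))$ for some $c>0$.

Suppose $0<|\alpha|^2\leq1/2$. Treating the regions $|\alpha u|\leq1$ and $|\alpha u|>1$ separately gives
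\[
\int_{|u|>R}|\varphi(\bar\alpha u)|^{1/|\alpha|^2}d^2u\leq\int_{|u|>R}e^{-c|u|^2}d^2u+|\alpha|^{-2}e^{-c(|\alpha|^{-2}-2)}\|\varphi\|_2^2 .
\]
The characteristic function of $\gamma$ is $\prod_q\varphi(\overline{n(q)}u)$. When $\|n\|_\infty^2\leq1/2$, we apply H\"older's inequality with the exponents $1/|n(q)|^2$, omitting any zero coordinates. It shows that the integral of the modulus of this product over $|u|>R$ is at most the largest of the above bounds with $\alpha=n(q)$.

Taking $R=0$ bounds $\rho_n$ uniformly. If instead $\|n\|_\infty^2>1/2$, a single term of the sum gives $\|\rho_n\|_\infty\leq2\|\rho\|_\infty$. As $\|n\|_\infty\to0$, the product tends to $e^{-|u|^2/4}$ uniformly on compact sets. Together with the tail bound, Fourier inversion now shows that
\[
e_n:=\|\rho_n-\rho_*\|_\infty\to0,\qquad\rho_*(x)=\frac{e^{-|x|^2}}\pi,
\]
uniformly over unit vectors of all dimensions.

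Next, let $g\geq0$ satisfy $\|g\|_\infty\leq e$ and $\int|x|^2g\,d^2x\leq2$. We claim that
\begin{equation}\label{gBound}
\int\frac{|x|}{|x-\beta|}\,g(x)\,d^2x\leq C\sqrt e
\end{equation}
for an absolute constant $C$ and every $\beta$. For every $R>0$, we have $\|g\|_1\leq\pi R^2e+2/R^2$, so that $\|g\|_1\leq C\sqrt e$. This handles the region $|x-\beta|\geq|\beta|/2$, where the fraction is at most $3$.

On the remaining disk, $|x|\leq3|\beta|/2$ and the mass of $g$ is at most $8/|\beta|^2$. For every $R>0$, the disk therefore contributes at most
\[
\frac32|\beta|\Big(2\pi Re+\frac8{|\beta|^2R}\Big).
\]
Choosing $R=1/(|\beta|\sqrt e)$ proves (\ref{gBound}).

Taking $g=\rho_n$ gives the second bound in the lemma. For the third, we note that rotation invariance gives
\[
\int\frac x{x-\beta}\,\rho_*(x)\,d^2x=\int_{|x|>|\beta|}\rho_*(x)\,d^2x=\pi\rho_*(\beta).
\]
Taking $g=|\rho_n-\rho_*|$ in (\ref{gBound}) then yields
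\[
\Big|\pi\rho_n(\beta)-\E\frac\gamma{\gamma-\beta}\Big|\leq\pi e_n+C\sqrt{e_n}.
\]
We define $\omega(\alpha)$ as the supremum of the right-hand side over unit vectors with $\|n\|_\infty\leq\alpha$. If $\xi$ is Gaussian, then $e_n=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BKMS} J. Banks, A. Kulkarni, S. Mukherjee, and N. Srivastava, Gaussian regularization of the pseudospectrum and Davies' conjecture, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{BNST} S. Belinschi, M. A. Nowak, R. Speicher, and W. Tarnowski, Squared eigenvalue condition numbers and eigenvector correlations from the single ring theorem, \emph{J. Phys. A} 50 (2017).
\bibitem{BCG} C. Bordenave, D. Chafa\"i, and D. Garc\'ia-Zelada, Convergence of the spectral radius of a random matrix through its characteristic polynomial, \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem{BD} P. Bourgade and G. Dubach, The distribution of overlaps between eigenvectors of Ginibre matrices, \emph{Probab. Theory Related Fields} 177 (2020).
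\bibitem{BCKP} T. Brailovskaya, N. Cook, T. Kemp, and F. Parraud, Eigenvalues of Brownian motions on $GL(N,\C)$, arXiv:2511.10535.
\bibitem{BGNTW} Z. Burda, J. Grela, M. A. Nowak, W. Tarnowski, and P. Warcho\l, Dysonian dynamics of the Ginibre ensemble, \emph{Phys. Rev. Lett.} 113 (2014).
\bibitem{CM} J. T. Chalker and B. Mehlig, Eigenvector statistics in non-Hermitian random matrix ensembles, \emph{Phys. Rev. Lett.} 81 (1998).
\bibitem{CEHS} G. Cipolloni, L. Erd\H{o}s, J. Henheik, and D. Schr\"oder, Optimal lower bound on eigenvector overlaps for non-Hermitian ensembles, \emph{J. Funct. Anal.} 287 (2024).
\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, and P. Zhong, Brown measures and spectral convergence for arbitrary GUE polynomials, arXiv:2611.12785.
\bibitem{DS} R. B. Dozier and J. W. Silverstein, On the empirical distribution of eigenvalues of large dimensional information-plus-noise-type matrices, \emph{J. Multivariate Anal.} 98 (2007).
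\bibitem{DHKcomplex} B. K. Driver, B. C. Hall, and T. Kemp, The complex-time Segal--Bargmann transform, \emph{J. Funct. Anal.} 278 (2020).
\bibitem{DHKBrown} B. K. Driver, B. C. Hall, and T. Kemp, The Brown measure of the free multiplicative Brownian motion, \emph{Probab. Theory Related Fields} 184 (2022).
\bibitem{Dub} G. Dubach, On eigenvector statistics in the spherical and truncated unitary ensembles, \emph{Electron. J. Probab.} 26 (2021).
\bibitem{EJ} L. Erd\H{o}s and H. C. Ji, Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{Fyo} Y. V. Fyodorov, On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles, \emph{Comm. Math. Phys.} 363 (2018).
\bibitem{GNT} J. Grela, M. A. Nowak, and W. Tarnowski, Eikonal formulation of large dynamical random matrix models, \emph{Phys. Rev. E} 104 (2021).
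\bibitem{GW} J. Grela and P. Warcho\l, Full Dysonian dynamics of the complex Ginibre ensemble, \emph{J. Phys. A} 51 (2018).
\bibitem{GKZ} A. Guionnet, M. Krishnapur, and O. Zeitouni, The single ring theorem, \emph{Ann. of Math.} 174 (2011).
\bibitem{HH} B. C. Hall and C.-W. Ho, The Brown measure of a family of free multiplicative Brownian motions, arXiv:2104.07859.
\bibitem{HZ} C.-W. Ho and P. Zhong, Deformed single ring theorems, arXiv:2210.11147.
\bibitem{JNNPZ} R. A. Janik, W. N\"orenberg, M. A. Nowak, G. Papp, and I. Zahed, Correlations of eigenvectors for non-Hermitian random-matrix models, \emph{Phys. Rev. E} 60 (1999).
\bibitem{Osm} M. Osman, Universality for diagonal eigenvector overlaps of non-Hermitian random matrices, preprint (2024).
\bibitem{RV1} M. Rudelson and R. Vershynin, Invertibility of random matrices: unitary and orthogonal perturbations, \emph{J. Amer. Math. Soc.} 27 (2014).
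\bibitem{RV2} M. Rudelson and R. Vershynin, Small ball probabilities for linear images of high-dimensional distributions, \emph{Int. Math. Res. Not.} (2015).
\bibitem{SST} A. Sankar, D. A. Spielman, and S.-H. Teng, Smoothed analysis of the condition numbers and growth factors of matrices, \emph{SIAM J. Matrix Anal. Appl.} 28 (2006).
\bibitem{TV} T. Tao and V. Vu, Random matrices: universality of ESDs and the circular law, with an appendix by M. Krishnapur, \emph{Ann. Probab.} 38 (2010).
\bibitem{WS} M. Walters and S. Starr, A note on mixed matrix moments for the complex Ginibre ensemble, \emph{J. Math. Phys.} 56 (2015).
\bibitem{Zha} L. Zhang, Mean eigenvector self-overlap in deformed complex Ginibre ensemble, preprint (2024).
\bibitem{Zho} P. Zhong, Brown measure of the sum of an elliptic operator and a free random variable in a finite von Neumann algebra, arXiv:2108.09844.
\end{thebibliography}
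\end{document}
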